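\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=*,label=(\arabic*)}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bH}{\mathbb H}
\newcommand{\bB}{\mathbb B}
\newcommand{\Pp}{\mathbb P_p}
\newcommand{\e}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

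\title{Sharp metastability transition for balanced two-dimensional bootstrap percolation without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider critical bootstrap percolation on $\Z^2$. Duminil-Copin and Hartarsky proved a sharp metastability transition for update families which are symmetric, isotropic and voracious. We remove the symmetry assumption, pass from isotropic to balanced families, and replace voracity by a strictly weaker condition, which holds in particular for all balanced majority rules on Cayley graphs of $\Z^2$. We also show that the convergence takes place at a polynomial rate.
\end{abstract}

\section{Introduction}
Bootstrap percolation is a monotone cellular automaton in which an infection spreads from a sparse random set. It is one of the simplest models of nucleation. In the classical $2$-neighbour version, which goes back to Chalupa, Leath and Reich \cite{CLR}, each site of $\Z^2$ starts infected with probability $p$ and otherwise becomes infected once two of its neighbours are. The time $\tau$ needed to infect the origin is almost surely finite \cite{vE}. Aizenman and Lebowitz \cite{AL} showed that $\log\tau$ has order $1/p$ as $p\to0$, and Holroyd \cite{Hol} showed that $p\log\tau\to\pi^2/18$ in probability. The error in this limit is now known to have order $\sqrt p$ \cite{GH,GHM,HM,HT}.

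For general critical rules, the order of $\log\tau$ was found by Bollob\'as, Duminil-Copin, Morris and Smith \cite{BDMS}. Sharp constants were first obtained for particular models \cite{HLR,DCvE,Duarte}. The most general result to date is due to Duminil-Copin and Hartarsky \cite{DCH}, building on a draft of Duminil-Copin and Holroyd, and covers symmetric, isotropic, voracious rules. In \cite[Section 6]{DCH}, the non-symmetric isotropic case and the more general balanced case are left open for voracious rules. Our aim is to settle both, under a weaker hypothesis than voracity and with a polynomial error term.

\subsection{\texorpdfstring{$\cU$}{U}-bootstrap percolation}
We use the framework of \cite{BSU,BDMS}. An \emph{update family} $\cU$ is a finite non-empty collection of finite non-empty subsets of $\Z^2\setminus\{0\}$, called \emph{rules}. Starting from $A_0=A\subseteq\Z^2$, set
\[A_{t+1}=A_t\cup\{x\in\Z^2:x+U\subseteq A_t\text{ for some }U\in\cU\}.\]
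The \emph{closure} of $A$ is $[A]=\bigcup_tA_t$, and $A$ is \emph{closed} if $[A]=A$. Let $\tau=\inf\{t:0\in A_t\}$. Under $\Pp$, sites belong to $A$ independently with probability $p$.

For $u\in S^1$, let $\bH_u=\{x\in\Z^2:\ip xu<0\}$. If $u$ has rational slope, the values $\ip xu$ with $x\in\Z^2$ form a group $\rho_u\Z$ with $0<\rho_u\le1$. We then write $l_u(j)=\{x\in\Z^2:\ip xu=j\rho_u\}$ for the \emph{lattice lines}, and $l_u=l_u(0)$. The direction $u$ is \emph{stable} if $\bH_u$ is closed, that is, if it contains no rule. In that case every half-plane with outer normal $u$ is closed. The \emph{difficulty} $\alpha(u)$ is $0$ if $u$ is unstable, and $\infty$ if $u$ is a non-isolated point of the set of stable directions. For isolated stable $u$, it is the least size of a set $Z$ such that $[\bH_u\cup Z]\setminus\bH_u$ is infinite. Such sets of least size are \emph{helping sets}. Following \cite{DCH}, we call $u$ \emph{voracious} if $l_u\subseteq[\bH_u\cup Z]$ for all helping sets $Z$.

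The family is \emph{critical} if each open semicircle contains a stable direction and some semicircle contains only finitely many. Its \emph{difficulty} is then the positive integer
\[\alpha=\min_{w\in S^1}\ \max_{u:\ip uw>0}\alpha(u).\]
A critical family is \emph{balanced} if $\alpha(u)\le\alpha$ on some closed semicircle. By \cite{BDMS}, these are exactly the critical families for which $\log\tau$ has order $p^{-\alpha}$. It is \emph{isotropic} if $\alpha(u)\le\alpha$ on the whole circle, and \emph{symmetric} if $-U\in\cU$ for all $U\in\cU$.

For a balanced family, the directions of difficulty larger than $\alpha$ form a compact subset of an open semicircle. Let $I$ be the shortest closed arc containing them. It has length less than $\pi$, and may be a point or empty. Set
\[\cV=\{\text{endpoints of }I\},\qquad\cS=\{u\notin I:\alpha(u)=\alpha\},\qquad\cT=\cS\cup\cV.\]
Each open semicircle meets $\cS$ or $I$, and in the latter case it meets $\cV$. Thus $\cT$ is a finite set of stable directions meeting every open semicircle.

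A set of sites is \emph{$d$-connected} if it is connected by steps of Euclidean length at most $d$. It is \emph{$d$-sparse} if each of its $d$-connected components has at most $\alpha$ sites.

\begin{definition}[Weak voracity]\label{def:weak}
An isolated stable direction $u$ is \emph{weakly voracious} if there is $K>0$ such that, for every finite $K$-sparse set $Z$, the closure $[\bH_u\cup Z]$ either contains $l_u$ or lies within distance $K$ of $\bH_u\cup Z$.
\end{definition}

This allows helping sets which infect only part of a line, or infect lines out of order. It only forbids the infection to travel far from the half-plane while leaving the first line incomplete.

\subsection{Main results}
\begin{theorem}\label{th:main}
Let $\cU$ be a balanced critical update family of difficulty $\alpha$ such that every direction in $\cS$ is weakly voracious. Then there exist $\lambda\in(0,\infty)$ and $\beta>0$ such that
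\[\lim_{p\to0}\Pp\left(|p^\alpha\log\tau-\lambda|\le p^\beta\right)=1.\]
\end{theorem}

The constant $\lambda$ is given by a variational problem for polygons growing inside a cone, see Definition~\ref{def:lambda}. The hypothesis holds in the following cases.

\begin{proposition}\label{prop:weak}
Let $\cU$ be balanced and let $u\in\cS$.
\begin{enumerate}
\item If $u$ is voracious, then it is weakly voracious.
\item Suppose that $\cU$ is a \emph{majority rule}: it consists of all subsets of size $|\cK|/2$ of a finite set $\cK=-\cK\subset\Z^2\setminus\{0\}$ generating $\Z^2$. Then $u$ is weakly voracious.
\end{enumerate}
\end{proposition}

The main result of \cite{DCH} is that $p^\alpha\log\tau$ converges in probability when $\cU$ is symmetric and isotropic and all its stable directions are voracious. By (1), Theorem~\ref{th:main} contains it, and proves \cite[Conjecture 6.1]{DCH} for all balanced voracious families, including those with infinitely many stable directions. To our knowledge, a polynomial rate was previously available only for particular models, such as those of \cite{GHM,BM,HM,HT}. The $2$-neighbour model shows that a power of $p$ is the best one can hope for in general.

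Here are two isotropic models not covered by \cite{DCH}. The first is $4$-neighbour bootstrap percolation on the knight's graph, which is the majority rule with $\cK=\{(\pm1,\pm2),(\pm2,\pm1)\}$. It has eight stable directions, all of difficulty $1$. For $u=(2,-1)/\sqrt5$, the set $\cK$ meets the lines $l_u(j)$ with $j\in\{0,\pm3,\pm4,\pm5\}$, so $[\bH_u\cup\{z\}]=\bH_u\cup l_u(1)$ for $z\in l_u(1)$. The model is therefore not voracious, but (2) applies. The second is a non-symmetric threshold rule with a triangular neighbourhood, for which we find $\lambda=\pi^2/36$ in Example~\ref{ex:triangle}.

Our proof follows the plan of \cite{AL,Hol,DCH}. In particular, the subadditive definition of growth rates, the form of the variational problem and the use of Minkowski sums come from \cite{DCH}. There are three main new steps. First, we encode the infections near a line by a word over a finite alphabet, which lets several helping sets cooperate. Second, we bound the probability of growth by a one-sided barrier argument and a sum over defects. This needs no symmetry and loses only a power of $p$. Third, we control the directions of $\cV$, using slightly tilted half-planes when they are not isolated.

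\subsection{Organization of the paper}
Section~\ref{sec:half} studies growth from a half-plane and proves Proposition~\ref{prop:weak}. Section~\ref{sec:setup} introduces the traversability functions, droplets and the constant $\lambda$. The upper and lower bounds on $\tau$ are proved in Sections~\ref{sec:upper} and~\ref{sec:lower}. Section~\ref{sec:future} describes what remains open.

\section{Growth from a half-plane}\label{sec:half}
From now on $\cU$ is a fixed balanced family, and $r$ is an integer bounding the norms of the elements of its rules. The letters $c,C$ denote positive constants which depend only on $\cU$ and may change from line to line. We will often use that a union of closed sets at mutual distances greater than $2r$ is closed. Also, a set of diameter $d$ lies in a closed set of diameter at most $Cd$, namely an intersection of half-planes with normals in $\cT$.

Let $\cQ_0$ consist of the four axis directions and all directions perpendicular to an element of a rule. On each open arc of $S^1\setminus\cQ_0$, the sign of $\ip yw$ is constant and non-zero for each element $y$ of a rule. Such an arc is therefore entirely stable, and then contained in $I$, or entirely unstable. In particular, $\cT\subseteq\cQ_0$.

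The first lemma is standard for $X=\bH_u$, see \cite{BDMS,HMez}.

\begin{lemma}[Bounded influence]\label{lem:influence}
Let $u$ be a stable direction of rational slope. Let $X\supseteq\bH_u$ be a closed set which is contained in a translate of $\bH_u$ and is invariant under translation by a non-zero element of $l_u$. There is $\kappa$ such that, whenever $|Z|\le\alpha$ and $[X\cup Z]\setminus X$ is finite, this set lies within distance $\kappa$ of $Z$. The same conclusion holds for unions of such sets $Z$ at mutual distances greater than $2\kappa+2r$.
\end{lemma}
\begin{proof}
The last assertion follows from the first, because a translate of a rule meets at most one of the sets $[X\cup Z]\setminus X$. We prove the first by induction on $|Z|$, assuming as we may that $Z\cap X=\varnothing$. Let $\kappa'$ work for smaller sets. If $Z$ is not $(2\kappa'+2r)$-connected, then $\kappa'$ works for $Z$ by the same observation. Otherwise $Z$, and hence $[Z]$, has bounded diameter. If $[Z]$ is at distance greater than $2r$ from $X$, then $[X\cup Z]=X\cup[Z]$. Up to the translations preserving $X$, only finitely many sets $Z$ remain.
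\end{proof}

For non-isolated $v\in\cV$, let $v_\sigma$ be obtained by rotating $v$ into $I$ by an angle $\sigma$. Tilting a half-plane in this way is the idea behind the icebergs of \cite{BDMS}.

\begin{lemma}[Tilted half-planes]\label{lem:tilt}
Let $v\in\cV$ be non-isolated and $0<\sigma\le c$. Then $v_\sigma$ is stable. Moreover, if $H=\{x\in\Z^2:\ip x{v_\sigma}<t\}$, $Z$ is finite and $x\in[H\cup Z]\setminus H$, then some $z\in Z$ satisfies $\ip{z-x}{v_\sigma}\ge\|z-x\|\sin\sigma$. In particular, $[H\cup Z]\setminus H$ is finite.
\end{lemma}
\begin{proof}
The arc of $S^1\setminus\cQ_0$ adjacent to $v$ inside $I$ is stable. So every rule contains some $y$ with $\ip yw>0$ for all $w$ in this arc. If $\sigma$ is at most half the length of the arc, this gives $\ip y{v_\sigma}\ge\|y\|\sin\sigma$. If $x\notin Z$, choose such a $y$ in the rule which infected $x$. Then $x+y$ is outside $H$ and was infected earlier. Repeat until $Z$ is reached, and add up the inequalities.
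\end{proof}

Say that a site $x$ is \emph{$(u,t)$-good} if it is infected by time $t$ when starting from $A\cup(x+\bH_u)$.

\begin{lemma}\label{lem:good}
Let $u\in\cQ_0\setminus I$.
\begin{enumerate}
\item If $u'$ is adjacent to $u$ in $\cQ_0$, there is a rule all of whose elements $y$ satisfy $\ip yu\le0$ and $\ip y{u'}\le0$. Consequently, $\bH_u$ and any $r$ consecutive sites of $l_u$ infect all of $l_u$.
\item For integer $t\ge1$, a given site is $(u,t)$-good with probability at least $1-\exp(-ctp^{\alpha(u)})$.
\end{enumerate}
\end{lemma}
\begin{proof}
The open arc between $u$ and $u'$ is unstable, so some rule lies in $\bH_w$ for all $w$ in the arc. This rule is as required. The two rules obtained from the two choices of $u'$ extend an infected run of $r$ sites of $l_u$ at its two ends.

Part (2) is trivial for unstable $u$. Otherwise, fix a helping set $Z$. Starting from $\bH_u\cup Z$, a new site is infected at each step, so at least $t$ sites $y\notin\bH_u$ are infected by time $t$. For each of them, $\bH_u-y\subseteq\bH_u$, and so
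\begin{equation}\label{eq:translate}
\bH_u\cup(Z-y)\text{ infects the origin by time }t.
\end{equation}
At least $t/\alpha^2$ of these sets $Z-y$ are pairwise disjoint, and each lies in $A$ with probability $p^{\alpha(u)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weak}]
For (1), apply Lemma~\ref{lem:influence} with $X=\bH_u$ and let $K=2\kappa+2r$. If a component of a $K$-sparse set is a helping set, then $l_u$ is infected. Otherwise the lemma gives the second alternative of Definition~\ref{def:weak}.

For (2), we adapt the classical perimeter argument. Put $\cK^0=\cK\cap l_u$ and $\cK^-=\cK\cap\bH_u$. Both are non-empty. Let $G$ be the group generated by $\cK^0$, and $\mathsf M\supseteq G$ the monoid generated by $\cK^0\cup\cK^-$. For $z\in\cK^-$, the group $\Z^2/(G+z\Z)$ is finite and generated by $\cK^0\cup\cK^-$, so $\mathsf M$ meets each of its classes. Adding $G$ and positive multiples of $z$, we see that $\mathsf M$ contains a translate of $\bH_u$.

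Call $X\supseteq\bH_u$ \emph{flat} if $X+\mathsf M\subseteq X$. Unions and closures of flat sets are flat. Given a finite set $Z$, let $Y=[\bH_u\cup Z]$ and let $X$ be the largest flat subset of $Y$, which is closed. We claim that $Y\setminus X$ is finite.

For a set $V$ of sites, let $E(V)$ count the pairs $(y,z)$ with $y\in V$ and $y+z\notin V$, with weight $1$ if $z\in\cK^0$ and weight $2$ if $z\in\cK^-$. Adding to $V$ a site with $i$ neighbours in $V$ changes $E$ by $|\cK|-2i$. Infecting sites one at a time, we obtain $E(Y)\le E(X\cup Z)<\infty$. Thus $y+(\cK^0\cup\cK^-)\subseteq Y$ for all $y\in Y$ outside a finite exceptional set.

The set $Y\setminus X$ lies in a strip parallel to $l_u$. If it is infinite, start from one of its sites very far from the exceptional set. After boundedly many steps in $\cK^-$, we reach $y\in Y\setminus X$ with $y+\cK^-\subseteq X$. Using the elements of $\cK^0$ which point away from the exceptional set, we find that $Y$ contains a half-line of $y+G$. The site of $y+G$ next to this half-line has at least $|\cK^-|+|\cK^0|/2=|\cK|/2$ neighbours in $Y$. By induction, $y+G\subseteq Y$. But $X\cup(y+G)$ is flat, contradicting maximality. This proves the claim.

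Suppose now that $l_u\not\subseteq Y$. Since $\mathsf M$ contains a translate of $\bH_u$, the set $X$ lies within distance $C$ of $\bH_u$. Being $G$-invariant, it belongs to a finite list which does not depend on $Z$. Take $\kappa$ from Lemma~\ref{lem:influence} valid for all closed sets in this list. If $Z$ is $(2\kappa+2r)$-sparse, the claim and the lemma show that $Y\setminus X$ lies within distance $\kappa$ of $Z$, as required.
\end{proof}

\section{Setup}\label{sec:setup}
We henceforth assume the hypothesis of Theorem~\ref{th:main}. Let $\cT^*$ be obtained from $\cT$ by replacing each non-isolated $v$ by a fixed $v_\sigma$ of rational slope, with $\sigma$ so small that $\cT^*$ still meets every open semicircle. Let $\kappa$ be valid in Lemma~\ref{lem:influence} for $X=\bH_u$ and all $u\in\cT^*$. Placing the half-plane far away shows that
\begin{equation}\label{eq:small}
[Z]\text{ lies within distance }\kappa\text{ of }Z\text{ whenever }|Z|\le\alpha.
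\end{equation}
Fix $K>2\kappa+2r$ such that, for each $u\in\cS$, Definition~\ref{def:weak} holds and some helping set lies in $\bB(K/2)$. Here $\bB(s)$ is the closed disc of radius $s$ about the origin. For isolated $v\in\cV$ we have $\alpha(v)>\alpha$, so the second alternative of Definition~\ref{def:weak} always holds, by Lemma~\ref{lem:influence}.

\subsection{Probabilistic tools}
We use the Harris inequality, by which increasing events are positively correlated, both for product measures \cite{Har} and for Poisson processes \cite{LP}. Increasing events \emph{occur disjointly} if they are witnessed by pairwise disjoint subsets of $A$. We need the following form of the van den Berg--Kesten inequality \cite{BK}, and recall the usual proof.

\begin{lemma}\label{lem:BK}
Let $(E_i)$ be finitely many increasing events depending on finitely many sites, let $\mathcal J$ be a family of sets of indices, and let $(A^i)$ be independent copies of $A$. Then
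\[\Pp\big(\exists J\in\mathcal J:(E_i)_{i\in J}\text{ occur disjointly}\big)\le\mathbb P\big(\exists J\in\mathcal J:A^i\in E_i\text{ for all }i\in J\big).\]
\end{lemma}
\begin{proof}
Replace the sites one at a time by independent copies, one for each index, and require witnesses to be disjoint only on sites not yet replaced. At each step, condition on everything except the current site. If the event does not need this site, it still holds after the replacement. If it holds only thanks to this site, then the site is used by a single index $i$, and after the replacement the event holds whenever the $i$-th copy is infected. So the probability never decreases.
\end{proof}

\subsection{The traversability functions \texorpdfstring{$h_u$}{hu}}\label{sec:h}
For any direction $u$, let $e_u$ be $u$ rotated anticlockwise by $\pi/2$. Fix $u\in\cS$ and write $\rho=\rho_u$. The \emph{abscissa} of $x$ is $\rho\ip x{e_u}$, so that consecutive sites of a lattice line have abscissae differing by $1$. Define the strips
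\[\Sigma_j=\{x\in\Z^2:0\le\ip xu-j\rho<3\alpha K\}.\]
A set $Z\subseteq\Sigma_j$ \emph{fills} $l_u(j)$ if, together with $\bigcup_{i<j}l_u(i)$, it infects all of $l_u(j)$. By stability, this process never goes above $\Sigma_j$. The proof of the next lemma is modelled on Shepherdson's treatment of two-way automata \cite{She}.

\begin{lemma}[Gaps]\label{lem:gaps}
There is an integer $N>K$ such that the following hold for every finite $Z\subset\Sigma_0$ filling $l_u$.
\begin{enumerate}
\item Suppose that $Z=Z_1\cup Z_2$, where the abscissae in $Z_2$ exceed those in $Z_1$ by at least $N$. Translate $Z_2$ by an integer multiple of $Ne_u/\rho$, so that this remains true. Then the resulting set fills $l_u$.
\item Suppose that the abscissae of $Z$ lie in an interval $J$ of length at least $N$. Then all sites of $l_u$ with abscissa in $J$ become infected, even if new infections are allowed only at abscissae within $N$ of $J$.
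\end{enumerate}
\end{lemma}
\begin{proof}
Divide $\Sigma_0$ into columns according to the integer part of the abscissa. These are translates of each other, and a rule reaches at most $r$ columns to either side. Consider a gap of $g\ge r$ initially healthy columns. Its \emph{response} $\phi_g$ is the following map. The input is a state of the $r$ columns on either side of the gap. We freeze these columns, run the dynamics inside the gap with $\bH_u$ infected, and output the final state of the first $r$ and the last $r$ columns of the gap.

The closure can be computed by running the dynamics alternately outside and inside the gap. Hence its restriction to the outside depends on the gap only through $\phi_g$. For the same reason, viewing a gap of $g+1$ columns as a gap of $g$ columns and one more column, $\phi_{g+1}$ is a function of $\phi_g$, and this function does not depend on $g$. There are finitely many possible responses, so $(\phi_g)$ is eventually periodic. Take $N$ to be a large multiple of the period. By Lemma~\ref{lem:good}(1), filling is equivalent to infecting $r$ consecutive sites of $l_u$ outside the gap, so (1) follows.

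If the right input is healthy, the left output of $\phi_g$ is non-decreasing in $g$. For large $g$ it therefore equals its limit, which is the response of an infinite gap. This and the mirror statement give (2).
\end{proof}

A \emph{cluster} is a non-empty set of at most $\alpha$ sites which lies in some $\Sigma_j$ and whose abscissae differ by at most $\alpha N$. It is \emph{full} if it has exactly $\alpha$ sites. A \emph{letter} is a cluster up to translation by multiples of $Ne_u/\rho$. Each strip contains finitely many letters. A sequence of clusters is \emph{spaced} if the abscissae in each one exceed those in the previous one by at least $N$.

By Lemma~\ref{lem:gaps}(1), whether the union of a spaced sequence in $\Sigma_j$ fills $l_u(j)$ depends only on the word formed by its letters. If it does, we call the word \emph{filling} for $l_u(j)$. Subwords need not be contiguous in what follows. We record three properties.
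\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} A word with a filling subword is filling. Conversely, every filling word has a filling subword of length at most $C$.
\item\label{W2} Every filling word contains a full letter.
\item\label{W3} There is a filling word of length $r$.
\end{enumerate}
The first part of \ref{W1} is monotonicity. The second follows from Higman's lemma \cite{Hig}: any set of words over a finite alphabet has finitely many minimal elements for the subword order. Property \ref{W2} follows from Lemma~\ref{lem:influence}. For \ref{W3}, apply \eqref{eq:translate} to a helping set in $\bB(K/2)$. It shows that any given site of $l_u$ is infected by $\bH_u$ and a suitable cluster in $\Sigma_0$, which can be chosen arbitrarily far away. Choose such clusters, far from each other, for $r$ consecutive sites.

\begin{definition}[Occupied lines]\label{def:occupied}
For $x>0$, attach to each full letter an independent Poisson process of intensity $\rho/N$ on $[0,x]$. Read the points attached to the letters in $\Sigma_j$ from left to right. The line $l_u(j)$ is \emph{occupied} if the resulting word can be made filling by inserting letters which are not full. Let $q_k(x)$ be the probability that $k$ given consecutive lines are occupied.
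\end{definition}

By \ref{W1}, being occupied is an increasing event.

\begin{proposition}\label{prop:h}
There is a non-increasing function $h_u:(0,\infty)\to(0,\infty)$ such that, for all $k\ge1$ and $x>0$,
\begin{gather}
e^{-(k+C)\rho h_u(x)}\le q_k(x)\le e^{-k\rho h_u(x)},\qquad q_1(x)\ge(1-e^{-cx})^r,\label{eq:q}\\
ce^{-Cx}\le h_u(x)\le-C\log(1-e^{-cx}).\label{eq:h}
\end{gather}
\end{proposition}
\begin{proof}
The Harris inequality gives $q_{k+k'}\ge q_kq_{k'}$. Hence $-k^{-1}\log q_k$ converges to its infimum, which we call $\rho h_u$. Since $\Sigma_j$ and $\Sigma_{j'}$ are disjoint for $|j-j'|>C$, independence gives $q_{i(k+C)}\le q_k^i$. Letting $i\to\infty$ yields the lower bound on $q_k$. Dividing $[0,x]$ into $r$ equal intervals and using \ref{W3} gives the lower bound on $q_1$, while \ref{W2} gives $q_1(x)\le1-e^{-Cx}$. Now \eqref{eq:h} follows by taking $k=1$. Finally, $q_k$ is non-decreasing in $x$.
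\end{proof}

\subsection{Droplets}
Let $\cR$ be a finite set of directions meeting every open semicircle. An \emph{$\cR$-droplet} is a non-empty set $P=\bigcap_{u\in\cR}\{x\in\R^2:\ip xu\le a_u\}$, possibly a segment or a point. We always take the \emph{radii} to be $a_u=a_u(P)=\max_{x\in P}\ip xu$. A \emph{droplet} is a $\cT$-droplet. When speaking of infection, we identify a region with the sites it contains.

Let $u^+$ and $u^-$ be the anticlockwise and clockwise neighbours of $u$ in $\cR$, at angles $\theta^\pm\in(0,\pi)$. The \emph{$u$-side} of $P$ is
\begin{equation}\label{eq:side}
\{a_uu+te_u:-b_u^-\le t\le b_u^+\},\qquad b_u^\pm=\frac{a_{u^\pm}-a_u\cos\theta^\pm}{\sin\theta^\pm}.
\end{equation}
Its length is $m_u=b_u^++b_u^-$, and the \emph{perimeter} is $\Phi(P)=\sum_um_u$. The \emph{hull} of a bounded set is the smallest $\cR$-droplet containing it. We write $P\vee P'$ for the hull of $P\cup P'$, whose radii are $\max(a_u(P),a_u(P'))$. We need the following elementary facts.
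\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} A vector $(a_u)$ gives the radii of an $\cR$-droplet if and only if all $m_u$ are non-negative. Minkowski sums of $\cR$-droplets are $\cR$-droplets, and $a_u$, $m_u$ and $\Phi$ are additive.
\item\label{D2} The perimeter is a linear combination of the radii with positive coefficients.
\item\label{D3} If $P\subseteq P'$, then $b_u^\pm(P')\ge b_u^\pm(P)-C(a_u(P')-a_u(P))$. Also, $\{x\in P:\ip xu\ge a_u-s\}$ has width at most $m_u+Cs$ in direction $e_u$.
\item\label{D4} If $P$ and $P'$ are at distance at most $d$, then $P\vee P'$ lies in a translate of $P+P'+O$, where $O$ is the hull of $\bB(d)$. Thus $\Phi(P\vee P')\le\Phi(P)+\Phi(P')+Cd$.
\item\label{D5} Suppose that all sides have length at least $d$, and that $x$ lies on the $u$-side at distance at least $d$ from its common vertex with the $u^-$-side. Then $\ip xw\le a_w-cd$ for all $w\in\cR\setminus\{u,u^+\}$. The same holds with $u^+$ and $u^-$ exchanged.
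\end{enumerate}
The first three follow from \eqref{eq:side}. For \ref{D4}, translate so that $0\in P$ and $y\in P'\cap\bB(d)$. Then $P+(P'-y)+O$ contains both $P$ and $P'$. For \ref{D5}, the affine function $a_w-\ip\cdot w$ is at least $cd$ at every vertex outside the $w$-side. This settles $w\ne u^-$, and the case $w=u^-$ is immediate.

As in \cite{BSU}, the upper bound uses a larger set of directions, namely $\cQ=(\cQ_0\setminus I)\cup\cV\supseteq\cT$. Every droplet is a $\cQ$-droplet, whose additional radii are linear in the original ones. Define the cone
\[\cC=\{x\in\R^2:\ip xv\le0\text{ for all }v\in\cV\}.\]
Since $I$ is shorter than $\pi$, we may fix $\zeta\in\R^2$ with $\ip\zeta v\ge1$ for all $v\in\cV$. In particular, $\cC$ has non-empty interior.

Fix a droplet $R$ and a $\cQ$-droplet $Q$ with all sides of length at least $1$, with $a_v=0$ for $v\in\cV$, and with all other radii positive. To construct them, circumscribe a polygon about a large circle. Then put the origin at its centre, at the midpoint of its $\cV$-side, or at the vertex shared by its two $\cV$-sides, according as $|\cV|$ is $0$, $1$ or $2$. Both $R$ and $Q$ contain $\cC\cap\bB(c)$ and are contained in $\cC$.

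\subsection{The sharp threshold constant \texorpdfstring{$\lambda$}{lambda}}
A \emph{path} is a non-decreasing family $(P_t)$ of droplets, indexed by a compact interval, whose radii are continuous and piecewise linear in $t$. Paths of $\cQ$-droplets are defined likewise.

\begin{definition}\label{def:lambda}
The \emph{work} of a path is
\[W=\sum_{u\in\cS}\int h_u(m_u(P_t))\,da_u(P_t),\]
with $h_u(0)=\infty$ and $\infty\cdot0=0$. Let $2\lambda_B$ be the infimum of $W$ over paths in $\cC$ which start at $\{0\}$ and end with perimeter at least $B$. This is non-decreasing in $B$, and we set $\lambda=\lim_{B\to\infty}\lambda_B$.
\end{definition}

This is a continuous version of the problem in \cite[Section 3.4]{DCH}, with the cone as an extra constraint. We integrate, instead of summing over steps of arbitrary size, because a side can shrink as it advances.

For any fixed droplet $P'$,
\begin{equation}\label{eq:mono}
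\text{the paths $(P_t+P')$ and $(P_t\vee P')$ have work at most that of $(P_t)$.}
\end{equation}
For the first, this follows from \ref{D1}. For the second, $a_u(P_t\vee P')$ increases only when it equals $a_u(P_t)$, and then the $u$-side of $P_t\vee P'$ contains that of $P_t$.

By \eqref{eq:h}, the work of $(tR)$ is at most $C\eta\log(2+1/\eta)$ over $t\le\eta$, and at most $Ce^{-cB}$ over $t\ge B$. Hence $\lambda<\infty$. On the other hand, until the perimeter reaches $1$ the integrands are at least $c$, and at that moment $\sum_{u\in\cS}a_u\ge c$ by \ref{D2}. Hence $\lambda>0$.

\begin{lemma}[Truncating $\lambda$]\label{lem:trunc}
Let $B\ge1$ and $\eta>0$.
\begin{enumerate}
\item There is a path in $\cC$ from $\{0\}$, of work at most $2\lambda_B+Ce^{-cB}$, whose last droplet has perimeter at most $CB$ and contains a disc of radius $cB$.
\item Suppose that a path starts inside $\bB(\eta)$, and that its last droplet has perimeter at least $B$ and satisfies $a_v\le\eta$ for all $v\in\cV$. Then its work is at least $2\lambda-Ce^{-cB}-C\eta\log(2+1/\eta)$.
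\end{enumerate}
\end{lemma}
\begin{proof}
Take a path as in Definition~\ref{def:lambda} of work at most $2\lambda_B+e^{-B}$, and stop it when the perimeter equals $B$. Every polygon satisfies $\sum_um_uu=0$. Taking the scalar product with $\zeta$ gives $\sum_{v\in\cV}m_v\le C\sum_{u\in\cS}m_u$, so $m_u\ge cB$ for some $u\in\cS$. Increase $a_u$ alone by $c'B$, with $c'$ a small constant. By \eqref{eq:side}, $m_u$ stays above $cB/2$ and no other side shrinks. This extends the path at a cost of at most $CBh_u(cB/2)$. By \ref{D3}, the region added contains a rectangle with both sides of order $B$. This proves (1).

The last droplet $P'$ of this path contains $x+cBR$ for some $x\in\cC$. Continuing along $(x+tR)\vee P'$ for $t\ge cB$ and using \eqref{eq:mono}, we get $\lambda\le\lambda_B+Ce^{-cB}$.

Now let $(P_t)$ be as in (2). The path $(P_t-\eta\zeta)$ lies in $\cC$ and starts inside $C\eta R$. Follow $(tR)$ up to $t=C\eta$, and then $((P_t-\eta\zeta)\vee C\eta R)$. The resulting path has work at least $2\lambda_B$, so (2) follows from \eqref{eq:mono}.
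\end{proof}

\begin{example}\label{ex:triangle}
Let $\cK$ consist of the nine non-zero sites of the triangle with vertices $(-1,-1)$, $(2,-1)$ and $(-1,2)$, and let $\cU$ consist of its subsets of size $4$. The stable directions are $(-1,0)$, $(0,-1)$ and $(1,1)/\sqrt2$. For each of them, a single site in $l_u\cup l_u(1)$ fills $l_u$, and a single site further away infects nothing. So $\alpha=1$, the family is isotropic and voracious, and a line is occupied exactly when it or the next line carries a point. Thus $\rho_uh_u(x)=g(\rho_ux)$, where $g$ is the exponential rate for having no two consecutive empty lines. Holroyd \cite{Hol} showed that $\int_0^\infty g=\pi^2/18$. Droplets are triangles, and $\rho_um_u$ has the same value $m=\sum_{w\in\cS}a_w/\rho_w$ for all three sides. Every path therefore has work $\int g(m)\,dm$, and $\lambda=\pi^2/36$.
\end{example}

\subsection{Constants}
For the rest of the paper, set
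\[n=p^{-\alpha},\qquad\delta=p^{1/(20\alpha)},\qquad\Gamma=\delta^{3/2}n,\qquad\e=p^\gamma,\qquad M=C_*\log(1/\e).\]
Here $C_*$ is a large constant depending on those in Proposition~\ref{prop:h} and Lemma~\ref{lem:trunc}. In particular, $h_u(\e/2)\le M$ and $q_1(\e/2)\ge e^{-M}$ for all $u\in\cS$, and we take $C_*$ so large that the terms $Ce^{-cM}$ below are at most $\e$. The exponent $\gamma\in(0,1/50]$ is chosen last, and no constant $c$ or $C$ depends on it. We may therefore assume $e^{CM}\le\delta^{-c}$ for each of the finitely many pairs $c,C$ that occur. Finally, $p$ is small enough. Note that $\Gamma$ and $\e n$ are positive powers of $1/p$.

\section{Proof of the upper bound}\label{sec:upper}
\begin{theorem}\label{th:upper}
As $p\to0$, we have $\Pp(p^\alpha\log\tau\le\lambda+\sqrt\e)\to1$.
\end{theorem}

\subsection{Lower bound on the probability of growth}
Let $C_0$ be a large constant, $D$ a $\cQ$-droplet and $u\in\cQ\setminus\cV$. If the $u$-side of $D$ lies along a lattice line, call it \emph{ready} if the following increasing event occurs. Starting from $A$ and the interior of $D$, some $r$ consecutive sites of the side, at distance at least $C_0$ from its ends, are infected by time $C_0\Phi(D)$. The next lemma is a form of the quasi-stability argument of \cite{BSU}.

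\begin{lemma}\label{lem:grow}
Let $(D_t)$ be a path of $\cQ$-droplets with sides of length at least $C_0$, perimeters at most $\ell$, and $a_v$ constant for $v\in\cV$. Suppose that each side is ready whenever it reaches a new lattice line. Then $A$ and the first droplet infect the last droplet, taking time at most $C\ell$ per line reached.
\end{lemma}
\begin{proof}
Consider a time $t$ at which some sides reach new lattice lines. By induction, all sites of $D_t$ off these sides are infected. Let the $u$-side be one of them. It acquires an infected run of $r$ sites, since it is ready. Its neighbour $u^+$ in $\cQ$ is also its neighbour in $\cQ_0$, so Lemma~\ref{lem:good}(1) provides a rule $U$ for $u$ and $u^+$. Let $x$ be the site following the run towards the $u^+$-side. If $x$ is in the relative interior of the $u$-side, then by \ref{D5} each site of $x+U$ lies in the interior of $D_t$ or in the run. So $x$ becomes infected.

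Continuing in both directions infects the relative interior of each new side. If an end of a new side is a site, the same rule now infects it, since only the interior of $D_t$ and the relative interiors of the two adjacent sides are needed.
\end{proof}

Suppose that all sides of $D$ have length at least $d\ge C$. By \ref{D5}, the interior of $D$ agrees with a half-plane within distance $cd$ of the midpoint of a side. The state of a site at time $t$ depends only on the initial state within distance $rt$. So, for a smaller $c$, the $u$-side is ready if its $r$ middle sites are $(u,\lfloor cd\rfloor)$-good. Lemma~\ref{lem:good}(2) and the Harris inequality give
\begin{equation}\label{eq:crude}
\Pp(\text{the $u$-side is ready})\ge\big(1-\exp(-cdp^{\alpha(u)})\big)^r.
\end{equation}
At the critical scale we need a sharp bound. Set $k=\lceil p^{-1/8}\rceil$.

\begin{lemma}\label{lem:poisson}
Let $u\in\cS$ and $x\in[\e/2,1/\e]$, and let $J$ be an interval of length $(x+\e/4)n$. With probability at least $q_k(x)/4$, each of $k$ given consecutive lines $l_u(j)$ is filled by $\{y\in A\cap\Sigma_j:\ip y{e_u}\in J\}$.
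\end{lemma}
\begin{proof}
We consider only the at most $Ck$ letters in the $k$ strips. Cut $J$ alternately into \emph{spacers} of length $p^{1/2}n$ and \emph{blocks} of length $p^{1/4}n$, beginning and ending with a spacer and discarding any remainder. We use the same names for the corresponding parts of the strips. The number $b$ of blocks satisfies $(x+\e/5)p^{-1/4}\le b\le2p^{-1/4}/\e$.

We ask that each spacer contain, at abscissa distance at least $N$ from its ends, an infected spaced realisation of every word in non-full letters of the length allowed by \ref{W1}. For a given spacer and word, this fails with probability at most $C\exp(-cp^{1/2}np^{\alpha-1})=C\exp(-cp^{-1/2})$. So all these requirements hold with probability at least $1/2$, independently of the blocks.

Mark a block with a full letter if it contains exactly one infected full cluster and this cluster represents that letter. Given that one full cluster is infected, the expected number of others in the block is at most $Ckp^{1/4}+Cp$. Hence each letter marks a given block with probability at least $\mu=(\rho_u/N)p^{1/4}(1-Cp^{1/8})$. After erasing marks at random, we may assume that this probability is exactly $\mu$.

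Read the marks on a Poisson number of independent blocks, with mean
\[\nu=\frac{\rho_ux}{N\mu}\le(x+\e/10)p^{-1/4}.\]
The resulting word has the same law as in Definition~\ref{def:occupied}. The Poisson number exceeds $b$ with probability at most
\[\exp\big(-(b-\nu)^2/(2b)\big)\le\exp(-c\e^3p^{-1/4})\le q_k(x)/2,\]
since $q_k(x)\ge e^{-Mk}$ and $\e\ge p^{1/50}$. So the marks on our $b$ blocks make all $k$ lines occupied with probability at least $q_k(x)/2$. In that case, by \ref{W1}, the spacers supply the missing letters of a filling word for each line.
\end{proof}

\subsection{Proof of Theorem~\ref{th:upper}}
\begin{proposition}\label{prop:nucleate}
There is $y\in\bB(CMn)$ such that $y+n^3Q$ is infected at time $Cn^6$ with probability at least $\exp\big(-(2\lambda+C\e\log(1/\e))n\big)$.
\end{proposition}
\begin{proof}
We apply Lemma~\ref{lem:grow} along three successive paths. They reach at most $Cn^3$ lines in total, which gives the time bound. All the events we require are increasing. By the Harris inequality, it suffices to add up their \emph{costs}, that is, the negative logarithms of their probabilities.

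\emph{Subcritical growth.} Require $CQ$ to be initially infected, and follow $(sQ)$ for $C\le s\le\e n$. By \eqref{eq:crude}, the cost is at most
\[C\log(1/p)+C\sum_{1\le i\le\e n}\log(Cn/i)\le C\e n\log(1/\e).\]

\emph{Critical growth.} Take $(P_t)$ from Lemma~\ref{lem:trunc}(1) with $B=M$, and follow $D_t=n(P_t+\e Q)$. All sides have length at least $\e n$, and at most $CMn$ lines are reached. Directions $u\in\cQ\setminus\cT$ have $\alpha(u)\le\alpha-1$, so by \eqref{eq:crude} their total cost is at most $CMne^{-c\e/p}\le1$.

For $u\in\cS$, group the lines reached into consecutive batches of $k$, the last one possibly shorter. Let $t_i$ be the time at which the first line of batch $i$ is reached, and put $x_i=m_u(P_{t_i})+\e/2$. The $u$-side of $D_{t_i}$ has length at least $(x_i+\e/2)n$. Let $J_i$ be the set of $e_u$-coordinates of its central part of length $(x_i+\e/4)n$. By \ref{D3}, throughout the batch the $u$-side extends at least $\e n/8-Ck$ beyond $J_i$ at both ends. Hence, by Lemma~\ref{lem:gaps}(2) and \ref{D5}, the event of Lemma~\ref{lem:poisson} for $J_i$ makes the side ready at each line of the batch. The time limit is met because the restricted dynamics involves at most $C\Phi(D_t)$ sites. By \eqref{eq:q}, this event costs at most $k\rho_uh_u(x_i)+CM$.

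During $[t_{i-1},t_i]$, the radius $a_u(P_t)$ increases by $k\rho_u/n$, and $m_u(P_t)\le m_u(P_{t_i})+Ck/n\le x_i$ by \ref{D3}. Therefore
\[k\rho_uh_u(x_i)\le n\int_{t_{i-1}}^{t_i}h_u(m_u(P_t))\,da_u(P_t).\]
The first batch costs at most $CMk$. Summing over batches and directions, the cost of this stage is at most
\[n(2\lambda+Ce^{-cM})+CMk+CM^2n/k+1\le(2\lambda+C\e)n.\]

\emph{Supercritical growth.} The last droplet contains $y+cMnQ$ for some $y\in\bB(CMn)$. Follow $(y+sQ)$ for $cMn\le s\le n^3$. By \eqref{eq:crude}, the cost is at most $C\sum_{i\ge cMn}e^{-ci/n}\le\e n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:upper}]
Let $\Lambda=\exp((\lambda+\sqrt\e/2)n)$. The event in Proposition~\ref{prop:nucleate} depends only on $A\cap\bB(Cn^6)$. Since $-\cC\cap\bB(\Lambda)$ contains a disc of radius $c\Lambda$, we can find $c\Lambda^2n^{-12}$ independent translates of this event, each concerning some $y'+n^3Q$ with $y'\in-\cC\cap\bB(\Lambda)$. With probability tending to $1$, one of them occurs.

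By Lemma~\ref{lem:good}(2), except with probability $C\Lambda^2e^{-cn^2}\to0$, every site of $\bB(2\Lambda)$ is $(u,\lfloor cn^3\rfloor)$-good for every $u\in\cQ\setminus\cV$. On this event, Lemma~\ref{lem:grow} shows that an infected $x+n^3Q$ with $x\in\bB(\Lambda)$ infects $x+(n^3+1)Q$ within time $Cn^3$. The latter set contains $x+z+n^3Q$ for all $z\in\cC\cap\bB(c)$. Moving along the segment from $y'$ to $0$ in at most $C\Lambda$ such steps, we obtain $\tau\le Cn^6+Cn^3\Lambda\le\exp((\lambda+\sqrt\e)n)$.
\end{proof}

\section{Proof of the lower bound}\label{sec:lower}
\begin{theorem}\label{th:lower}
As $p\to0$, we have $\Pp(p^\alpha\log\tau\ge\lambda-\sqrt\e)\to1$.
\end{theorem}

\subsection{Spanned droplets}
A \emph{lattice droplet} is the hull of a finite non-empty set $S$ of sites. It contains $[S]$, and we write $\Phi(S)$ for its perimeter. A lattice droplet is determined by $|\cT|$ of its sites, so a region of diameter $CMn$ contains at most $n^{3|\cT|}$ of them. Call $S$ \emph{linked} if $[S]$ is $2r$-connected. A lattice droplet $D$ is \emph{spanned} if it is the hull of a linked subset of $A$. We denote this event by $\cE(D)$. The next lemma is the usual spanning algorithm \cite{AL,BDMS}.

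\begin{lemma}\label{lem:span}
Let $S$ be a finite set of sites.
\begin{enumerate}
\item $S$ can be partitioned into linked sets, called its \emph{pieces}, whose closures are at mutual distances greater than $2r$ and have union $[S]$.
\item If $S$ is linked and $|S|\ge2$, it can be partitioned into two linked sets whose hulls are at distance at most $2r$.
\item If $S$ is linked and $C\le\ell\le\Phi(S)$, it has a linked subset with perimeter in $[\ell,3\ell]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start from the partition into singletons, and repeatedly merge two parts whose closures are at distance at most $2r$. The parts remain linked, since each newly infected site is within distance $r$ of an earlier one. The final partition gives (1). If $S$ is linked, only one part remains, and the last merger gives (2). For (3), apply (2) repeatedly, keeping the part of larger perimeter. By \ref{D4}, the last set with perimeter at least $\ell$ has perimeter at most $2\ell+C$.
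\end{proof}

For small droplets a rough estimate suffices. We derive it from the covering algorithm of \cite{BSU,BDMS}. See also \cite[Appendix A]{HMar}.

\begin{lemma}[Seed bound]\label{lem:seed}
There is a constant $c_0>0$ such that $\Pp(\cE(D))\le\delta^{c_0\Phi(D)}$ whenever $C\le\Phi(D)\le4\delta n$.
\end{lemma}
\begin{proof}
Let $P$ be a $\cT^*$-droplet and $|Z|<\alpha$. Apply Lemma~\ref{lem:influence} to each of the half-planes defining $P$, using Lemma~\ref{lem:tilt} to check finiteness for the tilted ones. This shows that $[P\cup Z]\setminus P$ lies within distance $\kappa$ of $Z$. By \eqref{eq:small}, the same is true for $P=\varnothing$.

Let $S$ be linked with hull $D$, and put $d=2\kappa+2r$. Call a $d$-connected component of $S$ \emph{light} if it has fewer than $\alpha$ sites, and let $j$ be the number of sites in the other components. Start with these $j$ sites as one-point $\cT^*$-droplets. Repeatedly replace two at distance at most $(\alpha+2)d$ by the $\cT^*$-hull of their union. By \ref{D4}, the final $\cT^*$-droplets have total perimeter at most $Cj$.

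Each light component $Z$ is within distance $d$ of at most one final $\cT^*$-droplet. Call it $P_Z$, with $P_Z=\varnothing$ if there is none, and put $X_Z=[P_Z\cup Z]\setminus P_Z$. Among the final $\cT^*$-droplets and the sets $X_Z$, only pairs $P_Z,X_Z$ can be within distance $2r$. The union of all these sets is therefore closed. It contains $S$, and its $2r$-connected components have diameter at most $C(j+1)$. As $S$ is linked, $\Phi(D)\le C(j+1)$.

Each of the $j$ sites lies in a $d$-connected subset of $S$ of size $\alpha$, and each such subset meets boundedly many others. So $S$ contains $i=\lceil c\Phi(D)\rceil$ disjoint ones. Hence
\[\Pp(\cE(D))\le\frac{(C\Phi(D)^2p^\alpha)^i}{i!}\le(C\Phi(D)/n)^i\le\delta^{c_0\Phi(D)}.\qedhere\]
\end{proof}

Fix a constant $L$ exceeding the lower thresholds in Lemmas~\ref{lem:span}(3) and~\ref{lem:seed}, and such that
\begin{equation}\label{eq:L}
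\delta^{c_0L/2}\le n^{-4|\cT|}.
\end{equation}
This is possible because $\delta$ is a fixed power of $1/n$.

\subsection{Upper bound on the probability of growth}
For lattice droplets $D'\subseteq D$, let $\cE(D',D)$ be the following increasing event: there are a set $S'\subset\Z^2$ with hull $D'$ and a set $S''\subseteq A$ such that $S'\cup S''$ is linked with hull $D$. Put
\[s_u=a_u(D)-a_u(D'),\qquad x_u=\frac{m_u(D)}n+\frac\e2,\qquad\omega(D',D)=\sum_{u\in\cS}h_u(x_u)s_u+M\sum_{v\in\cV}s_v.\]

\begin{proposition}\label{prop:cross}
If $\Phi(D)\le3Mn$ and $\Phi(D)-\Phi(D')\le3\delta n$, then
\[\Pp(\cE(D',D))\le\exp(-\omega(D',D)+\Gamma).\]
\end{proposition}

The idea is that every line between $D'$ and $D$ must either be filled from the side of $D'$ or pass near an unlikely concentration of infections. Growth coming from the opposite side is absorbed into the second possibility, which is why no symmetry is needed. We begin with the deterministic part.

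Set $\sigma=\delta^2$, $\Delta=\delta^{-3}$ and $C_1=3\alpha K+L+2r$. Given a finite set $S''$, call a piece of $S''$ \emph{large} if its perimeter is at least $L$, and \emph{small} otherwise. A \emph{group} is a $\Delta$-connected component of the union of the small pieces. It is \emph{crowded} if it has more than $\alpha$ sites. Each small piece lies in a single group.

\begin{lemma}[Barriers]\label{lem:barrier}
Let $w$ be an isolated direction of $\cT$ and $t\in\rho_w\Z$, or let $w=v_\sigma$ for a non-isolated $v\in\cV$ and $t\in\R$. Call $\ip xw-t$ the \emph{height} of $x$. Suppose that:
\begin{itemize}
\item $S'\cup S''$ is linked, $S'$ is non-empty and all its sites have negative height;
\item some site of $S''$ has height greater than $C_1$;
\item no crowded group and no hull of a large piece of $S''$ has a point with height in $[-C_1,C_1]$.
\end{itemize}
Then $w\in\cS$, and the lattice line of height $0$ is filled by a spaced sequence of clusters in its strip, whose full clusters are groups.
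\end{lemma}
\begin{proof}
Let $H$ be the set of sites of negative height. For each uncrowded group $Z$, choose $i\in\{0,\dots,\alpha\}$ such that $Z$ has no site with height in $[3iK,3(i+1)K)$. Let $Z^-$ and $Z^+$ be the parts of $Z$ below and above this interval. Set
\[Y=\bigcup_ZZ^-,\qquad X=[H\cup Y],\qquad S^+=S''\setminus(H\cup Y).\]
The set $Y$ is $K$-sparse, and by stability all heights in $X$ are less than $3\alpha K$.

Suppose first that $w\in\cS$ and that $X$ contains the line of height $0$. Cut $Y\setminus H$ at every gap of at least $N$ between consecutive abscissae. Since $\Delta$ is large, each part lies in a single uncrowded group. The parts therefore form a spaced sequence of clusters, and the full ones are entire groups. This is the desired conclusion.

In all other cases, we claim that $[S^+]$ is at distance greater than $2r$ from $X$. Since the closures of the pieces are more than $2r$ apart, it suffices to prove this for $[S^+\cap V]$, where $V$ is a piece meeting $S^+$. If $V$ is large, its hull is convex and so lies above height $C_1$. If $V$ is in a crowded group, its hull lies above height $C_1-L$. Both cases are settled by the choice of $C_1$. If $V$ is in an uncrowded group $Z$, then $[S^+\cap V]$ lies within distance $K$ of $Z^+$, by \eqref{eq:small}. Moreover, $Z^+$ is more than $3K$ higher than $H\cup Z^-$, and at distance more than $\Delta$ from the other groups. We distinguish two cases.

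If $w$ is isolated, then $X$ lies within distance $K$ of $H\cup Y$. This follows from weak voracity for $w\in\cS$, and from Lemma~\ref{lem:influence} for $w\in\cV$. The distance in question is then at least $K>2r$.

If $w=v_\sigma$, then by Lemma~\ref{lem:tilt} each $x\in X\setminus H$ is within distance $C/\sigma$ of some $z\in Y$ which is at least as high. If $z\in Z^-$, or if $x\in H$, then $x$ is at least $2K$ lower than $[S^+\cap V]$. If $z$ is in another group, the distance from $x$ to $[S^+\cap V]$ is at least $\Delta-C/\sigma-K>2r$.

This proves the claim. So $X\cup[S^+]$ is closed and contains $S'\cup S''$. The $2r$-connected set $[S'\cup S'']$ is contained in this union and meets both of its parts, which is impossible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cross}]
Write $\omega=\omega(D',D)$. By \ref{D2}, $\sum_us_u\le C\delta n$, so $\omega\le CM\delta n$. Let $S',S''$ witness the event. If a piece of $S''$ has perimeter greater than $\delta n$, then by Lemma~\ref{lem:span}(3) some lattice droplet in $D$ with perimeter in $[\delta n,3\delta n]$ is spanned. By Lemma~\ref{lem:seed} and the choice of $\gamma$, this has probability at most
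\begin{equation}\label{eq:huge}
n^{3|\cT|}\delta^{c_0\delta n}\le e^{-\omega}.
\end{equation}
We now suppose that there is no such piece.

\smallskip\noindent\textbf{Step 1. Test lines and defects.}
For isolated $u\in\cT$, the \emph{test lines} of $u$ are the lines $\ip xu=t$ with $t\in\rho_u\Z$ and $a_u(D')<t<a_u(D)-C_1$. For non-isolated $v\in\cV$, put $a=\max_{x\in D'}\ip x{v_\sigma}$. The test lines of $v$ are the lines $\ip x{v_\sigma}=t$ with $t\in\Z$ and $a<t<a+s_v-\sigma\Phi(D)-C_1$. A site $x$ on the $v$-side of $D$ satisfies $\ip x{v_\sigma}\ge a+s_v-\sigma\Phi(D)$. Thus every test line satisfies the first two hypotheses of Lemma~\ref{lem:barrier}.

For $u\in\cS$, the \emph{$u$-cap} is $\{x\in D:\ip xu>a_u(D')\}$. A set \emph{spoils} a test line if it is within distance $C_1$ of it. A \emph{defect} is a set $d$ which spoils some test line and is of one of the following kinds:
\begin{enumerate}[label=(\roman*)]
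\item a lattice droplet in $D$ with perimeter in $[L,\delta n]$;
\item a $\Delta$-connected set of more than $\alpha$ sites of $D$;
\item a full cluster, for some direction in $\cS$, which lies in two different caps.
\end{enumerate}
In case (i), set $E_d=\cE(d)$ and $\|d\|=\Phi(d)$. In the other cases, set $E_d=\{d\subseteq A\}$ and $\|d\|=|d|$. A defect spoils at most $C\|d\|$ test lines.

Let $\cD$ consist of the defects which are hulls of large pieces or are groups, and put $\|\cD\|=\sum_{d\in\cD}\|d\|$. By Lemma~\ref{lem:barrier}, $\cD$ spoils all test lines of each $v\in\cV$, so
\begin{equation}\label{eq:hard}
s_v\le C(\|\cD\|+M\delta^2n).
\end{equation}
For $u\in\cS$, each test line not spoiled by $\cD$ has a filling word whose full letters are realised by a spaced sequence of groups in the $u$-cap. These groups are within distance $C_1$ of the line, so they are not in $\cD$. In particular, they are not of kind (iii), so none is used for two different directions. Distinct groups and large pieces are disjoint. Hence the events $E_d$ for $d\in\cD$ and the events $\{Z\subseteq A\}$ for the groups $Z$ used all occur disjointly.

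\smallskip\noindent\textbf{Step 2. A fixed set of defects.}
Fix a set $\cD$ of defects satisfying \eqref{eq:hard}. We bound the probability of the situation just described using Lemma~\ref{lem:BK}. The indices are the defects in $\cD$ and the pairs $(u,Z)$, where $Z$ is a full cluster for $u$ in the $u$-cap. We obtain the bound $\prod_{d\in\cD}\Pp(E_d)\prod_{u\in\cS}\pi_u$. Here $\pi_u$ is the probability that every unspoiled test line of $u$ has a spaced sequence as above, when each full cluster in the $u$-cap is present \emph{independently} with probability $p^\alpha$.

To bound $\pi_u$, cut the range of abscissae of the cap into intervals of length $N$. By \ref{D3}, at most $\rho_u(m_u(D)+C\delta n)/N$ intervals are needed. Each letter has exactly one representative whose smallest abscissa lies in a given interval, and the members of a spaced sequence belong to different intervals. Associate with these intervals consecutive subintervals of $[0,x_u]$ of length $-(N/\rho_u)\log(1-p^\alpha)$. They fit, because $C\delta+CMp^\alpha\le\e/2$. In the model of Definition~\ref{def:occupied}, declare a cluster present if its letter has a point in the corresponding subinterval. This gives the required law and respects the order in spaced sequences. So $\pi_u$ is at most the probability that all unspoiled test lines are occupied.

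There are $j\ge s_u/\rho_u-C$ test lines of $u$, of which at most $C\|\cD\|$ are spoiled. By the Harris inequality and \eqref{eq:q}, with $q_0=1$,
\[\pi_u\le q_j(x_u)\,q_1(x_u)^{-C\|\cD\|}\le\exp\big(-h_u(x_u)s_u+CM(\|\cD\|+1)\big).\]
Together with \eqref{eq:hard}, this gives $\prod_u\pi_u\le\exp(-\omega+CM\|\cD\|+CM^2\delta^2n)$.

\smallskip\noindent\textbf{Step 3. Summing over defects.}
Summing over $\cD$ and adding \eqref{eq:huge}, we get
\begin{equation}\label{eq:sum}
\Pp(\cE(D',D))\le e^{-\omega}+\exp\Big(-\omega+CM^2\delta^2n+\sum_d\Pp(E_d)e^{CM\|d\|}\Big).
\end{equation}
We bound the last sum one kind at a time. Defects of kind (i) contribute at most $1$, by Lemma~\ref{lem:seed}, \eqref{eq:L} and $e^{CM}\le\delta^{-c_0/2}$.

A defect of kind (ii) contains one of the at most $CM\delta n^2$ sites of $D$ within distance $C_1$ of a test line. A given site lies in at most $(C\Delta^2)^i$ sets of size $i$ which are $\Delta$-connected. Since $\Delta^{2(\alpha+1)}\le p^{-3/5}$, these defects contribute at most
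\[CM\delta n^2\sum_{i>\alpha}\big(C\Delta^2pe^{CM}\big)^i\le\delta n\,p^{2/5}e^{CM}\le\delta^2n.\]

Finally, the caps of opposite directions are disjoint, and any other two caps share at most $C(\delta n)^2$ sites. So defects of kind (iii) contribute at most $C(\delta n)^2p^\alpha e^{CM}\le\delta^{7/4}n$. All error terms in \eqref{eq:sum} are thus $o(\Gamma)$, which completes the proof.
\end{proof}

\subsection{The probability of spanning a droplet}
We now carry out Holroyd's hierarchy argument \cite{Hol}, at a polynomially small scale as in \cite{GHM}. It is convenient to phrase it as an induction with a subadditive potential. Define the \emph{relaxed work} of a path by
\[\widetilde W=\sum_{u\in\cS}\int h_u(m_u(P_t)+\e)\,da_u(P_t)+M\sum_{v\in\cV}\int da_v(P_t).\]
It also satisfies \eqref{eq:mono}. For a droplet $P$, let $F(P)$ be the infimum of $\widetilde W$ over all paths which start at a single point and end with a droplet containing $P$. These paths need not stay in $\cC$. Clearly $F$ is non-decreasing and translation invariant.

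\begin{lemma}\label{lem:F}
The function $F$ has the following properties.
\begin{enumerate}
\item $F(P)\le CM\Phi(P)$ and $F(P+P')\le F(P)+F(P')$.
\item For $D'\subseteq D$ as in Proposition~\ref{prop:cross}, $nF(D/n)\le nF(D'/n)+\omega(D',D)$.
\item If $\Phi(P)\ge M$, then $F(P)\ge2\lambda-C\e\log(1/\e)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first bound in (1), dilate $P$ from one of its points, and use \ref{D2} and $h_u(\e)\le M$. For the second, take paths $(P_t)$ and $(P'_t)$ for $P$ and $P'$, indexed by $[0,1]$. Follow $(P_t+P'_0)$ and then $(P_1+P'_t)$, and apply \eqref{eq:mono}.

For (2), let $(P_t)$ interpolate linearly between $D'/n$ and $D/n$. By \eqref{eq:side}, $m_u(P_t)+\e\ge m_u(D)/n-C\delta+\e\ge x_u$. So this path has relaxed work at most $\omega(D',D)/n$. Any path ending at $P'\supseteq D'/n$ can be continued by $(P_t\vee P')$, and \eqref{eq:mono} gives the claim.

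For (3), take a path $(P_t)$ for $P$, translated to start at the origin. Let $\eta\ge0$ be the final value of $\sum_{v\in\cV}a_v$. The path $(P_t+\e R)$ has work at most $\widetilde W-M\eta$. Applying Lemma~\ref{lem:trunc}(2) to it, with $\eta+C\e$ in place of $\eta$, gives
\[\widetilde W\ge M\eta+2\lambda-Ce^{-cM}-C(\eta+\e)\log(1/\e).\]
By the choice of $C_*$, the terms involving $\eta$ have a non-negative sum.
\end{proof}

\begin{proposition}[Spanning bound]\label{prop:spanning}
For every lattice droplet $D$ with $\delta n\le\Phi(D)\le3Mn$,
\[\Pp(\cE(D))\le\exp\big(-(1-\e)nF(D/n)-2\Gamma\big).\]
\end{proposition}
\begin{proof}
Write $f(D)=(1-\e)nF(D/n)$. We use induction on $\lfloor\Phi(D)/(\delta n)\rfloor$. If $\Phi(D)\le4\delta n$, then $f(D)+2\Gamma\le CM\delta n$, and Lemma~\ref{lem:seed} suffices by the choice of $\gamma$.

Let $\Phi(D)>4\delta n$, and let $S_0\subseteq A$ be linked with hull $D$. Split it repeatedly using Lemma~\ref{lem:span}(2), letting $S_{i+1}$ be the part of $S_i$ with larger perimeter. Let $i$ be the first index with $\Phi(S_i)\le\Phi(D)-\delta n$.

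\smallskip\noindent\textbf{Case 1.} Suppose that $\Phi(S_i)\ge\Phi(D)-3\delta n$, and let $D'$ be the hull of $S_i$. Then $\cE(D')$ and $\cE(D',D)$ occur disjointly, witnessed by $S_i$ and $S_0\setminus S_i$. By \ref{D2} and \eqref{eq:h}, $\omega=\omega(D',D)\ge e^{-CM}\delta n$, so $\e\omega\ge2\Gamma$. For a given $D'$, Lemma~\ref{lem:BK}, the induction hypothesis, Proposition~\ref{prop:cross} and Lemma~\ref{lem:F}(2) bound the probability by
\[\exp(-f(D')-2\Gamma-\omega+\Gamma)\le\exp(-f(D)-3\Gamma).\]

\smallskip\noindent\textbf{Case 2.} Suppose that $\Phi(S_i)<\Phi(D)-3\delta n$. Let $D'$, $D_1$ and $D_2$ be the hulls of $S_{i-1}$, $S_i$ and $S_{i-1}\setminus S_i$. Then $\Phi(D')>\Phi(D)-\delta n$, so \ref{D4} gives $\Phi(D_1)\ge\Phi(D_2)\ge2\delta n-C\ge\delta n$. The induction hypothesis therefore applies to $D_1$ and $D_2$. The events $\cE(D_1)$, $\cE(D_2)$ and $\cE(D',D)$ occur disjointly. By \ref{D4} and Lemma~\ref{lem:F}(1), $f(D')\le f(D_1)+f(D_2)+CM$. For given $D',D_1,D_2$, the probability is thus at most
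\[\exp\big(-f(D_1)-f(D_2)-4\Gamma-\omega(D',D)+\Gamma\big)\le\exp(-f(D)-3\Gamma+CM).\]

There are at most $n^C$ choices of droplets in the two cases, and $n^Ce^{CM}\le e^\Gamma$. A union bound completes the induction.
\end{proof}

\subsection{Proof of Theorem~\ref{th:lower}}
\begin{proof}[Proof of Theorem~\ref{th:lower}]
We conclude as in \cite{AL}. Let $\Lambda=\exp((\lambda-\sqrt\e)n)$. If $\tau\le\Lambda$, then $0\in[A\cap\bB(r\Lambda)]$. By Lemma~\ref{lem:span}(1), there is a linked set $S\subseteq A\cap\bB(r\Lambda)$ whose hull contains the origin.

If $\Phi(S)<L$, then $A$ meets $\bB(L)$, which has probability at most $Cp$.

If $L\le\Phi(S)<Mn$, then by Lemma~\ref{lem:span}(3) some lattice droplet in $\bB(Mn)$ with perimeter in $[L,3L]$ is spanned. By Lemma~\ref{lem:seed} and \eqref{eq:L}, this has probability at most $n^{-|\cT|}$.

If $\Phi(S)\ge Mn$, then some lattice droplet which meets $\bB(r\Lambda)$ and has perimeter in $[Mn,3Mn]$ is spanned. There are at most $\Lambda^2n^C$ such droplets. By Proposition~\ref{prop:spanning} and Lemma~\ref{lem:F}(3), the probability is at most
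\[\Lambda^2n^C\exp\big(-(2\lambda-C\e\log(1/\e))n\big)\le e^{-\sqrt\e\,n}.\]
All three bounds tend to $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Combine Theorems~\ref{th:upper} and~\ref{th:lower}, and take $\beta=\gamma/2$.
\end{proof}

\section{Future directions}\label{sec:future}
Conjecture 6.1 of \cite{DCH} predicts a sharp transition for every critical family, and we have not proved it in full. Two cases remain.

The first consists of balanced families for which weak voracity fails, such as the sublattice examples of \cite[Section 6]{DCH}. There a partially infected region can advance indefinitely without completing the lines behind it. The hypothesis enters our proof only in Lemma~\ref{lem:barrier}. Without it, however, a single polygon no longer describes the state of the growth, and a different variational problem seems to be needed.

The second consists of unbalanced families. For these, $\log\tau$ has order $p^{-\alpha}\log^2(1/p)$ by \cite{BDMS}, and growth in directions of difficulty larger than $\alpha$ contributes to the leading term.

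Finally, we have made no attempt to optimise $\beta$. It would be interesting to know which exponents can occur for the second-order term among the families covered by Theorem~\ref{th:main}.

\begin{thebibliography}{99}
\bibitem{AL} M. Aizenman and J. L. Lebowitz, \emph{Metastability effects in bootstrap percolation}, J. Phys. A \textbf{21} (1988), 3801--3813.
\bibitem{BK} J. van den Berg and H. Kesten, \emph{Inequalities with applications to percolation and reliability}, J. Appl. Probab. \textbf{22} (1985), 556--569.
\bibitem{Duarte} B. Bollob\'as, H. Duminil-Copin, R. Morris and P. Smith, \emph{The sharp threshold for the Duarte model}, Ann. Probab. \textbf{45} (2017), 4222--4272.
\bibitem{BDMS} B. Bollob\'as, H. Duminil-Copin, R. Morris and P. Smith, \emph{Universality for two-dimensional critical cellular automata}, Proc. Lond. Math. Soc. (3) \textbf{126} (2023), 620--703.
\bibitem{BSU} B. Bollob\'as, P. Smith and A. Uzzell, \emph{Monotone cellular automata in a random environment}, Combin. Probab. Comput. \textbf{24} (2015), 687--722.
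\bibitem{BM} K. Bringmann and K. Mahlburg, \emph{Improved bounds on metastability thresholds and probabilities for generalized bootstrap percolation}, Trans. Amer. Math. Soc. \textbf{364} (2012), 3829--3859.
\bibitem{CLR} J. Chalupa, P. L. Leath and G. R. Reich, \emph{Bootstrap percolation on a Bethe lattice}, J. Phys. C \textbf{12} (1979), L31--L35.
\bibitem{DCvE} H. Duminil-Copin and A. C. D. van Enter, \emph{Sharp metastability threshold for an anisotropic bootstrap percolation model}, Ann. Probab. \textbf{41} (2013), 1218--1242.
\bibitem{DCH} H. Duminil-Copin and I. Hartarsky, \emph{Sharp metastability transition for two-dimensional bootstrap percolation with symmetric isotropic threshold rules}, Probab. Theory Related Fields \textbf{190} (2024), 445--483, arXiv:2303.13920.
\bibitem{vE} A. C. D. van Enter, \emph{Proof of Straley's argument for bootstrap percolation}, J. Stat. Phys. \textbf{48} (1987), 943--945.
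\bibitem{GH} J. Gravner and A. E. Holroyd, \emph{Slow convergence in bootstrap percolation}, Ann. Appl. Probab. \textbf{18} (2008), 909--928.
\bibitem{GHM} J. Gravner, A. E. Holroyd and R. Morris, \emph{A sharper threshold for bootstrap percolation in two dimensions}, Probab. Theory Related Fields \textbf{153} (2012), 1--23.
\bibitem{Har} T. E. Harris, \emph{A lower bound for the critical probability in a certain percolation process}, Proc. Cambridge Philos. Soc. \textbf{56} (1960), 13--20.
\bibitem{HMar} I. Hartarsky and L. Mar\^ech\'e, \emph{Refined universality for critical KCM: lower bounds}, Combin. Probab. Comput. \textbf{31} (2022), 879--906.
\bibitem{HMez} I. Hartarsky and T. R. Mezei, \emph{Complexity of two-dimensional bootstrap percolation difficulty: algorithm and NP-hardness}, SIAM J. Discrete Math. \textbf{34} (2020), 1444--1459.
\bibitem{HM} I. Hartarsky and R. Morris, \emph{The second term for two-neighbour bootstrap percolation in two dimensions}, Trans. Amer. Math. Soc. \textbf{372} (2019), 6465--6505.
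\bibitem{HT} I. Hartarsky and A. Teixeira, \emph{Bootstrap percolation is local}, arXiv:2404.07903 (2024).
\bibitem{Hig} G. Higman, \emph{Ordering by divisibility in abstract algebras}, Proc. London Math. Soc. (3) \textbf{2} (1952), 326--336.
\bibitem{Hol} A. E. Holroyd, \emph{Sharp metastability threshold for two-dimensional bootstrap percolation}, Probab. Theory Related Fields \textbf{125} (2003), 195--224.
\bibitem{HLR} A. E. Holroyd, T. M. Liggett and D. Romik, \emph{Integrals, partitions, and cellular automata}, Trans. Amer. Math. Soc. \textbf{356} (2004), 3349--3368.
\bibitem{LP} G. Last and M. Penrose, \emph{Lectures on the Poisson process}, Cambridge University Press, 2018.
\bibitem{She} J. C. Shepherdson, \emph{The reduction of two-way automata to one-way automata}, IBM J. Res. Develop. \textbf{3} (1959), 198--200.
\end{thebibliography}
\end{document}
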